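# Continuity of the hard-core phase transition on $\mathbb Z^2$ and sub-polynomial approximation of pressure in the whole non-uniqueness region

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every phase transition of the hard-core model on $\mathbb Z^2$ is continuous. We also prove that, at every activity with more than one Gibbs measure, out-of-phase clusters have exponential tails. The same results hold for the Ising antiferromagnet in any uniform field. As an application, throughout the non-uniqueness region the pressure can be approximated within $1/N$ in deterministic time $\exp(O(\sqrt{\log N}))$.

## 1. Introduction

The *hard-core model* on $\mathbb Z^2$, or hard-square gas, is a standard model of ordering caused by exclusion alone. Dobrushin [10] showed that it has one Gibbs measure at small activity $\gamma$ and two chequerboard phases at large activity. From series expansions, Gaunt and Fisher [15] predicted in 1965 that the transition is *continuous*. Numerically it occurs at $\gamma\approx3.796$ [2].

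Uniqueness is known for $\gamma<2.538$ [24] and non-uniqueness for $\gamma>5.3506$ [5]. There are never more than two extremal Gibbs measures [17]. As far as we know, continuity has remained open, and so has exponential decay at a general point of the non-uniqueness region. The model has no known exact solution, and the Griffiths inequalities do not apply to it. On other graphs it can behave quite differently [6, 9].

The same gap limits what is known about computing the *pressure*. Gamarnik and Katz [14] and Pavlov [23] approximated it within $1/N$ in time polynomial in $N$, in part of the uniqueness region. Adams, Briceño, Marcus and Pavlov [1] obtained such an algorithm in the non-uniqueness region. They represented the pressure by a limit of half-plane probabilities $\pi_n$, proved that $\pi_n$ converges exponentially for $\gamma>468$, and expected that this range could be enlarged. Contour expansions also give polynomial time at large activity [18].

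Our main result (Theorem 5.5) is a dichotomy valid at every activity. Either the Gibbs measure is unique and the influence of the boundary decays at least polynomially, or there are two phases and out-of-phase connections decay exponentially. It follows that the non-uniqueness region is open and that the order parameter is continuous. At each boundary point of the region the Gibbs measure is unique and the boundary influence lies between two power laws (Corollary 5.6). All of this holds equally for the Ising antiferromagnet in a field.

The exponential convergence of [1] therefore holds in the entire non-uniqueness region. We also improve the running time there from polynomial in $N$ to $\exp(O(\sqrt{\log N}))$ (Corollary 8.2). This is the rate expected heuristically of corner transfer matrix methods [8, 22].

The dichotomy follows a strategy developed for the random-cluster and loop models by Duminil-Copin, Sidoravicius and Tassion [12], Duminil-Copin, Glazman, Peled and Spinka [11], and Duminil-Copin and Tassion [13]. We take strip densities, bridges and the pushing of boundary conditions from [13], and symmetric domains from Beffara and Duminil-Copin [3]. The hard-core model has no spin-flip symmetry. However, once a fair coin is placed on each face, the lattice symmetries that exchange the two sublattices act as a self-duality.

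The algorithm is a form of tensor renormalization [20, 25]. Its analysis rests on a low-rank theorem (Theorem 7.1), which holds for any isotropic nearest-neighbour model whose cylinder pressures converge exponentially. Zbarsky [26] obtained a similar square-root exponent for counting self-avoiding walks, by choosing sparse cuts. Our argument needs no series expansion.

We do not prove that the non-uniqueness region is an interval. Our results hold at all of its points and all of its boundary points, whatever its shape.

Sections 2 and 3 contain background. Section 4 proves the crossing estimates and Section 5 the dichotomy. Section 6 deduces exponential convergence. The low-rank theorem is in Section 7 and the algorithm in Section 8.

## 2. Definitions and preliminaries

### 2.1. The lattice and its triangulation

A *site* is a point $x\in\mathbb Z^2$. It is *even* or *odd* according to the parity of $x_1+x_2$. Add a point at the centre of each unit square (*face*) and join it to the four corners. This gives a triangulation $\mathbb T$, and the words *vertex*, *path* and *adjacent* refer to $\mathbb T$.

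We write $\partial D$ for the set of vertices outside $D$ that are adjacent to $D$, and $B_n$ for the set of vertices in $[-n,n]^2$. Distances are in the supremum norm. Rectangles are closed and have integer corners. Cylinders $\mathbb Z_M\times[0,h]$ and tori always have even periods. A *circuit* is a simple cycle winding around a cylinder, and a *disc* is the closed region bounded by a contractible simple cycle.

Suppose each vertex has a sign. A $-$ *path* is a path of vertices of sign $-$, and similarly for $+$. We write $x\overset{-}{\leftrightarrow}y$ if a $-$ path joins $x$ to $y$. We use two standard facts about triangulations (see [19, Chapter 2]).

**(T1)** A rectangle has either a horizontal $-$ crossing or a vertical $+$ crossing, but not both. If the boundary of a disc consists of four arcs of alternating signs, exactly one pair of opposite arcs is joined in the disc by a path of its sign.

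**(T2)** If a $-$ path joins two boundary arcs of a disc, there is an extremal such path on either side. The event that it equals a given path depends only on the signs on that path and on that side of it. The same holds for paths required to avoid part of the boundary except at their ends, and for circuits in a band of a cylinder.

### 2.2. Pressure

An *isotropic nearest-neighbour model* consists of a finite alphabet $\mathcal A$, positive site weights, and a non-zero symmetric matrix of non-negative edge weights. The weight of a configuration is the product of its site and edge weights. The *pressure* $\mathrm P$ is the limit, over large squares, of the logarithm of the total weight divided by the number of sites.

The letters $C$ and $c$ denote positive constants that may change from line to line. In Sections 4 and 5 they do not depend on the parameters of the model.

## 3. Main models: hard-core and Ising antiferromagnet

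### 3.1. Definitions

Let $\gamma>0$ and $0\le b\le1$. Each site is vacant or occupied. An occupied site has weight $\gamma$, an edge of $\mathbb Z^2$ with both ends occupied has weight $b$, and all other weights are $1$. The case $b=0$ is the *hard-core model*. The case $b>0$ is the *Ising antiferromagnet* at arbitrary temperature and uniform field.

Give a site $x$ the sign $s_x=+$ if it is even and occupied, or odd and vacant. Otherwise put $s_x=-$. Give the face centres independent fair signs.

For a finite set $D$ of vertices and arbitrary signs $\xi$ outside $D$, let $\mu_D^\xi$ be the resulting law on $D$. Only edges meeting $D$ are counted, so $\xi$ need not be feasible. The same definition applies on cylinders and tori. These measures have the Markov property on $\mathbb T$.

A lattice symmetry is *even* if it preserves parity and *odd* otherwise. Even symmetries preserve the model. Odd symmetries preserve it after all signs are reversed.

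### 3.2. Stochastic dominance

Order the signs by $-<+$. An edge has weight $b\le1$ if its even end is $+$ and its odd end is $-$, and weight $1$ otherwise. The weights are therefore log-supermodular. Hence $\mu_D^\xi$ satisfies the FKG inequality and is stochastically increasing in $\xi$ (see [16]).

The measures $\mu^\pm_{B_n}$ converge to the maximal and minimal Gibbs measures $\mu^\pm$. The *boundary influence*
$$m_n:=\mu^+_{B_n}(s_0=+)-\mu^-_{B_n}(s_0=+)$$
decreases to the *order parameter* $m$, the difference between the two sublattice densities under $\mu^+$. The Gibbs measure is unique if and only if $m=0$.

**Lemma 3.1.** *Let $\mu,\mu'$ be two of these measures, possibly conditioned on signs outside a finite set $D$ of vertices that are random under both. Suppose each vertex of $\partial D$ is almost surely $-$ under $\mu$ or almost surely $+$ under $\mu'$. Then $\mu(E)\ge\mu'(E)$ for every decreasing event $E$ depending on $D$.*

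*Proof.* Every boundary condition on $D$ that occurs under $\mu$ lies below every one that occurs under $\mu'$. ∎

**Lemma 3.2.** *Let $\mu$ be a Gibbs measure, or a finite-volume measure whose domain contains the finite set $\Lambda$. For $x\in\Lambda$,*
$$0\le\mu^+_\Lambda(s_x=+)-\mu(s_x=+)\le\mu(x\overset{-}{\leftrightarrow}\Lambda^c).$$

*Proof.* The first inequality is monotonicity. For the second, reveal $\Lambda^c$, the $-$ clusters meeting $\Lambda^c$, and their neighbours. Suppose $x$ is in none of these clusters. Then either $x$ has been revealed as $+$, or it lies in an unrevealed set $D\subseteq\Lambda$ with $+$ boundary. In the latter case $\mu_D^+(s_x=+)\ge\mu_\Lambda^+(s_x=+)$. ∎

## 4. Crossing estimates

Every statement in this section also holds with the signs reversed.

### 4.1. Gluing

**Lemma 4.1.** *Let the boundary of a disc $Q$ consist of consecutive arcs $a_1,a_2,a_3,a_4$, with signs $-,+,-,+$. Suppose an odd symmetry preserves $Q$ and exchanges the pairs $\{a_1,a_3\}$ and $\{a_2,a_4\}$. With this boundary condition, a $-$ path joins $a_1$ to $a_3$ with probability $1/2$.*

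*Proof.* By (T1), the symmetry maps this event to its complement. ∎

Call a rectangle *slim* if its length is odd and is at least its width. For a square we specify which direction is the length. Let $U_S$ be the event that all lengthwise $-$ crossings of $S$ are connected by $-$ paths in $S$.

**Lemma 4.2.** *Let $S$ be a slim rectangle whose interior vertices are random under the finite-volume measure $\mu$. Let $F$ be an event that is decreasing in the signs of $S$ and implies that $S$ has a lengthwise $-$ crossing. Then $\mu(F\cap U_S)\ge\mu(F)/2$.*

*Proof.* Suppose the length is vertical. Condition on the leftmost and rightmost $-$ crossings $\alpha_1,\alpha_2$. If they meet, $U_S$ holds. Otherwise let $D$ be the set of interior vertices strictly between them, and condition also on all signs outside $D$.

Widen $S$ to a square $Q$ with the same top and bottom lines. Assign each corner to the side that follows it clockwise. Put $-$ on the left and right sides and $+$ on the other two. The side of $Q$ is odd, so the quarter turn about its centre is an odd symmetry, and Lemma 4.1 applies.

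Let $E$ be the event that $\alpha_1$ and $\alpha_2$ are joined by a path whose inner vertices lie in $D$ and are $-$. A horizontal $-$ crossing of $Q$ implies $E$. Every vertex of $\partial D$ lies on $\alpha_1\cup\alpha_2$ or on a $+$ side of $Q$. By Lemma 3.1, $E$ has conditional probability at least $1/2$. By FKG this remains true given $F$. Finally $E$ implies $U_S$, since every lengthwise $-$ crossing lies between $\alpha_1$ and $\alpha_2$. ∎

### 4.2. Pushing a boundary condition

**Lemma 4.3.** *Let $H$ be odd and sufficiently large, and let $M$ be a multiple of $H!$. Let $\nu$ be the measure on $\mathbb Z_M\times[0,H]$ with $-$ on row $0$ and $+$ on row $H$. With probability at least $e^{-CM/H}$ there is a $-$ circuit between heights $H/4$ and $3H/4$.*

*Proof.* We work in the band between rows $\lceil H/4\rceil$ and $H-\lceil H/4\rceil$. Relabel its rows $0,\dots,n$, and note that $n$ is odd. The measure $\nu$ is invariant under even horizontal translations and under reflections in vertical lines through sites. It is also invariant under turning the cylinder upside down and reversing signs.

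By (T1) and the last symmetry, $R=[0,2n+1]\times[0,n]$ has a horizontal $-$ crossing with probability at least $1/2$, or a vertical $-$ crossing with probability at least $1/2$.

**Part I: horizontal crossings.** Translate $R$ by multiples of $n+1$. Consecutive translates overlap in squares of side $n$, and these squares are disjoint. By FKG, all translates are crossed with probability at least $2^{-M/(n+1)}$. Apply Lemma 4.2 in each overlap in turn. With probability at least $4^{-M/(n+1)}$ the crossings join up and contain a circuit.

**Part II: vertical crossings.** Put $k=2\lfloor n/18\rfloor$ and $I_j=[jk,(j+1)k]\times\{0\}$. Let $V_j$ be the event that a $-$ path in the band starts in $I_j$, never returns to row $0$, and reaches row $n$. At most $20$ of the segments cover the base of $R$, so $\nu(V_j)\ge1/40$.

Let $G_0$ be the event that a $-$ path joins $I_0$ to $I_2$ in $[-3k,12k]\times[0,n]$, and let $G_j$ be its translate by $jk$. Paths realizing $G_j$ and $G_{j+1}$ have interlaced endpoints on row $0$, so they meet. Thus $\bigcap_jG_j$ gives a circuit. By FKG it suffices to prove $\nu(G_0)\ge c$.

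Consider the box $W=[-3k,4k]\times[0,n]$. Let $V^\uparrow$ be the event that $V_0$ is realized inside $W$. Let $V^\to$ be the event that a $-$ path in $W$ joins $I_0$ to the right side, meeting row $0$ only at its start and the right side only at its end. The event $V_0$ implies $V^\uparrow$, $V^\to$ or the mirror image of $V^\to$. So one of $V^\uparrow$ and $V^\to$ has probability at least $1/120$.

Suppose it is $V^\uparrow$. By FKG, this event and its translate by $2k$ occur together with probability at least $120^{-2}$. Both paths cross the slim rectangle $[-3k,6k]\times[0,n]$ lengthwise, and Lemma 4.2 gives $\nu(G_0)\ge c$.

Suppose it is $V^\to$. By FKG, it is enough to show that
$$\nu(G_0)\ge\tfrac12\,\nu(V^\to\cap V_2).\tag{4.1}$$
Condition on the outermost path $\alpha$ realizing $V^\to$, that is, the one farthest from the lower right corner of $W$. Let $\theta$ be the reflection in the line $x_1=4k+\frac12$, which is an odd symmetry. The paths $\alpha$ and $\theta\alpha$, with the edge joining their last vertices, form an arch. The arch and row $0$ bound a symmetric disc $\Omega$, whose interior has not been examined.

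On $V_2$, a $-$ path runs from $I_2$ through the interior of $\Omega$ to the arch. If it ends on $\alpha$, then $G_0$ occurs. So assume that some such path ends on $\theta\alpha$. Condition on the extremal one $\zeta$ on the side away from $\alpha$, and let $w\in\theta\alpha$ be its endpoint. To prove (4.1), we show that $\zeta$ is joined to $\alpha$ with conditional probability at least $1/2$.

If $w$ is the last vertex of $\theta\alpha$, it is adjacent to $\alpha$ and we are done. Otherwise let $\beta$ be the part of $\zeta$ strictly after its last visit to $\{x_1\le4k+\frac12\}$. It starts at an interior site of $\Omega$ with $x_1=4k+1$. Let $a_1$ be the part of $\alpha$ from $\theta w$ onwards, and put
$$a_2=\theta a_1,\qquad a_3=\beta\setminus\{w\},\qquad a_4=\theta a_3.$$
These four arcs form a simple cycle. It bounds a disc $Q\subseteq\Omega$ to which Lemma 4.1 applies.

Let $D$ be the set of interior vertices of $Q$ lying strictly on the same side of $\zeta$ as $\alpha$. None of them has been examined. Each vertex of $\partial D$ lies on $\alpha\cup\zeta$ or on $a_2\cup a_4$. Since $a_3\subseteq\zeta$, a $-$ path from $a_1$ to $a_3$ in $Q$ contains a path from $\alpha$ to $\zeta$ whose inner vertices lie in $D$. Lemmas 3.1 and 4.1 give the required bound $1/2$. ∎

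**Lemma 4.4.** *Fix $\delta\in(0,1)$. Let $h$ be sufficiently large and let $M$ be a multiple of $h!$. On $\mathbb Z_M\times[0,h]$ put $-$ on row $0$ and arbitrary signs on row $h$. With probability at least $e^{-C_\delta M/h}$ there is a $-$ circuit with heights in $[(1-\delta)h,h)$.*

*Proof.* Let $E_y$ be the event that there is a $-$ circuit with heights in $[y,h)$. Thus $E_0$ always holds. For $y<(1-\delta)h$ put $y'=y+\lceil(h-y)/5\rceil$.

With $-$ on row $y$ and $+$ on row $h$, Lemma 4.3 gives $E_{y'}$ probability at least $e^{-CM/(h-y)}$. (If $h-y$ is even, first move the $+$ row down by one, using Lemma 3.1.)

Now, given $E_y$, condition on the lowest $-$ circuit $\Gamma$ with heights in $[y,h)$. Let $D$ be the set of vertices between $\Gamma$ and row $h$. The upper envelope of $\Gamma$ and any circuit at heights at least $y'$ lies in $\Gamma\cup D$, again at heights at least $y'$. Lemma 3.1 therefore gives $\mu(E_{y'}\mid E_y)\ge e^{-CM/(h-y)}$. A number of such steps depending only on $\delta$ completes the proof. ∎

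## 5. Dichotomy and continuity

### 5.1. Line tension

Let $p_M(h)$ be the probability of a $-$ circuit in $\mathbb Z_M\times[0,h]$ with $+$ on both boundary rows. It is non-decreasing in $h$. Define
$$\tau(h):=\liminf_{M=j!,\ j\to\infty}-\frac1M\log p_M(h),\qquad \tau:=\lim_{h\to\infty}\tau(h).$$
These numbers are finite for large $h$, since a middle row is entirely $-$ with probability at least exponential in $M$.

**Lemma 5.1.** *Given any signs outside the interior of a band of height $h$ and circumference $M$, the probability that the band contains three circuits with signs $+,-,+$ in this order is at most $p_M(h)$.*

*Proof.* Condition on the lowest and highest $+$ circuits and apply Lemma 3.1 between them. ∎

**Proposition 5.2.** *If $h$ is a sufficiently large power of $2$, then $\tau\le\tau(h)\le\tau+C/h$.*

*Proof.* Work in $\mathbb Z_M\times[0,3h]$ with $+$ on both boundary rows. With probability at least $p_M(h)$ there is a $-$ circuit below height $h$. Condition on the lowest one and on the signs at heights at least $2h$. Lemmas 3.1 and 4.4 show that a $-$ circuit with heights in $[15h/8,2h)$ has total probability at least $p_M(h)e^{-CM/h}$.

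Next condition only on the signs with heights in $[15h/8,2h]$. Apply Lemma 4.4 with reversed signs, from the top row downwards and from the bottom row upwards. With conditional probability at least $e^{-CM/h}$ there are $+$ circuits with heights in $(2h,17h/8]$ and in $[14h/8,15h/8)$.

The three circuits lie in a band of height $h/2$. Lemma 5.1 gives $p_M(h)e^{-CM/h}\le p_M(h/2)$, and so
$$\tau(h/2)\le\tau(h)+C/h.$$
Sum this inequality over dyadic scales. ∎

### 5.2. Zero and positive tension

**Proposition 5.3.** *If $\tau=0$, then $m_n\le Cn^{-c}$.*

*Proof.* Let $h$ be a large power of $2$, and use the same cylinder of height $3h$. Divide it into $J=M/(18h)$ translates of $R=[0,18h]\times[0,3h]$. In $R$, let $S_1,\dots,S_4$ be the slim rectangles $[a,a+3h+1]\times[0,3h]$ with $a=0,4h,10h,14h$. Let $O$ be the event that a $-$ cycle in $[4h,13h+1]\times[0,3h]$ surrounds $K=[8h,9h]\times[h,2h]$.

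By FKG, with probability at least $p_M(h)^2$ there are $-$ circuits both below height $h$ and above height $2h$. Apply Lemma 4.2 in every translate of $S_2$ and $S_3$. This joins the two circuits on either side of each translate of $K$. So all translates of $O$ occur with probability at least $p_M(h)^24^{-J}$.

These events do not depend on the translates of $S_1$ and $S_4$, in which the two boundary rows are lengthwise $+$ crossings. By Lemma 4.2, at a further cost of $4^{-J}$, all these rectangles have vertical $+$ crossings.

For an upper bound, condition in each translate of $R$ on the leftmost such crossing of $S_1$ and the rightmost one of $S_4$. Let $a$ be the probability of $O$ in $R$ with $+$ boundary. By Lemma 3.1,
$$a^J\ge p_M(h)^2\,16^{-J}.$$
Proposition 5.2 now gives $a\ge e^{-36h\tau(h)}/16\ge c$. By monotonicity, $O$ has probability at least $c$ under every boundary condition on $R$.

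Translate so that $K=B_{h/2}$ and $R\subseteq B_{10h}$. Use the scales $h=32^j$, conditioning from the outside in. Under $\mu^+_{B_n}$, a $+$ path leaves $B_n$ from the origin with probability at most $Cn^{-c}$. Lemma 3.2 with reversed signs finishes the proof. ∎

**Proposition 5.4.** *For all sites $x,y$,*
$$\mu^+(x\overset{-}{\leftrightarrow}y)\le e^{-\tau\|x-y\|}.\tag{5.1}$$
*If $\tau>0$, then $\mu^+\ne\mu^-$.*

*Proof.* By symmetry assume that $y_1-x_1=\|x-y\|=r\ge1$. Let $\Lambda$ be a box containing $x$ and $y$, and let $a$ be the $\mu_\Lambda^+$-probability that they are joined by a $-$ path.

Reflect this event in the vertical line through $y$, and translate both copies by multiples of $2r$. Place the resulting $M/r$ events in a sufficiently tall cylinder with $+$ boundary rows. Each has probability at least $a$, and together they produce a $-$ circuit. By FKG, $p_M(h)\ge a^{M/r}$. Hence $a\le e^{-r\tau(h)}\le e^{-r\tau}$. Letting $\Lambda$ increase proves (5.1).

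If $\tau>0$, then by (5.1) and Borel–Cantelli, $\mu^+$-almost surely some box is surrounded by no $-$ cycle. So there is an infinite $+$ path. Under $\mu^-$ there is none, by (5.1) with reversed signs. ∎

### 5.3. The main theorem

We regard $\{b=0\}$ and $\{b>0\}$ as two separate parameter spaces. The distance between $(\gamma,b)$ and $(\gamma',b')$ is $\Delta=|\log(\gamma/\gamma')|+|\log(b/b')|$, with the second term omitted for the hard-core model.

**Theorem 5.5.** *For every $\gamma>0$ and $b\in[0,1]$, exactly one of the following holds.*

1. *$\tau=0$, the Gibbs measure is unique, and $m_n\le Cn^{-c}$.*
2. *$\tau>0$, the Gibbs measure is not unique, connections decay exponentially as in (5.1), and $0\le m_n-m\le16ne^{-\tau n}$.*

*Moreover, the tensions of two parameters at distance $\Delta\le1$ differ by at most $C\sqrt\Delta$.*

*Proof.* The alternative follows from Propositions 5.3 and 5.4. A path leaving $B_n$ from the origin visits one of the $8n$ sites at distance $n$. So Lemma 3.2 and (5.1), applied to both $\mu^+$ and $\mu^-$, give the bound on $m_n-m$.

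Changing the parameters multiplies the weight of each cylinder configuration by a factor between $e^{-2Mh\Delta}$ and $e^{2Mh\Delta}$. Thus $\tau(h)$ changes by at most $4h\Delta$. By Proposition 5.2, $\tau$ changes by at most $4h\Delta+C/h$. Take $h$ of order $\Delta^{-1/2}$. ∎

**Corollary 5.6.** *For the hard-core model, and for the Ising antiferromagnet in a field, the non-uniqueness region is open and the order parameter $m$ is continuous. At every boundary point of the region the Gibbs measure is unique and*
$$\frac1{16(n+1)}\le m_n\le Cn^{-c}.$$
*At distance $\Delta\le1$ from such a point, $m\le C\Delta^c$.*

*Proof.* The region is $\{\tau>0\}$, which is open. On it, the continuous functions $m_n$ converge to $m$ locally uniformly.

A change of size $\Delta$ in the parameters changes $m_n$ by at most $Cn^2\Delta$. So at distance $\Delta$ from any point of uniqueness, $m\le Cn^{-c}+Cn^2\Delta$ for every $n$. Optimizing over $n$ gives continuity there, and the Hölder bound.

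The lower bound is a standard finite-size argument (compare [21]). Couple $\mu^+_{B_{2n+1}}$ and $\mu^-_{B_{2n+1}}$ monotonically. Each of the $4(2n+1)$ sites of $\partial B_n$ disagrees with probability at most $m_n$. Hence $m_{2n+1}\le8(n+1)m_n^2$. In terms of $u_n=16(n+1)m_n$ this says $u_{2n+1}\le u_n^2$, so $u_n<1$ for a single $n$ forces $m=0$. Therefore $u_n\ge1$ on the non-uniqueness region, and by continuity on its closure. ∎

## 6. Exponential convergence in the non-uniqueness region

From now on constants may depend on the model.

### 6.1. Half-plane probabilities

For the hard-core model, let $\pi_n$ be the probability that $s_0=+$ under $\mu^+_{B_n}$, conditioned on all sites lexicographically before the origin being $+$. This is the quantity studied in [1].

**Proposition 6.1.** *The limit $\hat\pi=\lim_n\pi_n$ exists, and $0\le\pi_n-\hat\pi\le8ne^{-\tau n}$.*

*Proof.* Let $\mu$ be the corresponding conditioned measure in any rectangle containing $B_n$. Apply Lemma 3.2, with $\Lambda$ the set of unconditioned vertices of $B_n$. Since $\mu$ dominates $\mu^+$,
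$$0\le\pi_n-\mu(s_0=+)\le\mu^+(0\overset{-}{\leftrightarrow}B_n^c)\le8ne^{-\tau n}.$$
In particular $\pi_n$ is non-increasing, and the claim follows. ∎

### 6.2. Cylinder pressures

Consider any isotropic nearest-neighbour model. Define the weight of a face as the product of the fourth roots of its site weights and the square roots of its edge weights. For a rectangle $R$, let $Z_R(\sigma)$ be the product of its face weights, summed over the interior spins, with boundary spins $\sigma$. Write $\|Z_R\|$ for the Euclidean norm of this vector.

For even $L$, let $V_L$ be the transfer matrix of a ring of $L$ faces. It is symmetric with non-negative entries. Let $\lambda_L$ be its largest eigenvalue, and put
$$\varepsilon(L):=\log\lambda_L-\mathrm PL.$$
The partition function of the $L\times M$ torus is $\operatorname{Tr}V_L^M=\operatorname{Tr}V_M^L$. The second part of the next lemma is classical (see [7]).

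**Lemma 6.2.** *For an $a\times w$ rectangle, $\|Z_R\|^2\le|\mathcal A|^{w+1}\lambda_{2w}^a$. Along even $L$, the ratio $\varepsilon(L)/L$ decreases to $0$, and $L^{-2}\log\operatorname{Tr}V_L^L\to\mathrm P$.*

*Proof.* Glue $R$ to a mirror copy along the whole boundary. This gives $\|Z_R\|^2=\langle v,V_{2w}^av\rangle$, where $v$ is the indicator of the $|\mathcal A|^{w+1}$ mirror-symmetric ring configurations. The first claim follows.

The Schatten norm $(\operatorname{Tr}V_M^L)^{1/L}$ is non-increasing in even $L$. Taking $M$-th roots and letting $M\to\infty$ shows the same for $\lambda_L^{1/L}$. Finally, for the $L\times L$ square,
$$\lambda_L^L\le\operatorname{Tr}V_L^L\le\sum_\sigma Z_R(\sigma)\le e^{CL}\|Z_R\|\le e^{CL}\lambda_{2L}^{L/2},$$
and the sum is $e^{\mathrm PL^2+o(L^2)}$. ∎

We say that the model satisfies *condition* **(E)** if $\varepsilon(L)\le Ce^{-cL}$ for all even $L$.

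We now return to the models of Section 3. For a torus $T$, write $\mu_T$ for the measure, $Z_T$ for the partition function and $|T|$ for the number of sites.

**Lemma 6.3.** *Let both periods of $T$ be at least $18\ell$, and let $A$ be the event that no $-$ path has diameter $2\ell$ or more. Then $Z_T\,\mu_T(A)\le e^{\mathrm P|T|}$.*

*Proof.* Multiply each weight by $e^{tN_+}$, where $t\ge0$ and $N_+$ is the number of $+$ sites. This preserves FKG and monotonicity. Let $\rho(t)$ be the density of $+$ sites in the maximal Gibbs measure.

On a large square torus the density of $+$ sites is at most $\rho(t)+o(1)$. The all-$+$ configuration has weight $e^t\sqrt\gamma$ per site. Integrating in $t$ and using Lemma 6.2,
$$t+\tfrac12\log\gamma-\mathrm P\le\int_0^t\rho(u)\,du.\tag{6.1}$$

Let $Z(t)$ be the total weight of $A$ on $T$. For a site $x$, perform the exploration of Lemma 3.2 with $\Lambda=x+B_{2\ell}$. On $A$, the site $x$ is revealed as $+$ or lies in an unrevealed planar set with $+$ boundary. Since $A$ is increasing, FKG shows that the probability of $s_x=+$ given $A$ is at least its value in the maximal Gibbs measure. Summing over $x$ gives $(\log Z)'(t)\ge|T|\rho(t)$. With (6.1),
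$$Z(0)\le e^{\mathrm P|T|}\,Z(t)\,(e^t\sqrt\gamma)^{-|T|}.$$
The right side tends to $e^{\mathrm P|T|}$ as $t\to\infty$. ∎

**Theorem 6.4.** *Condition* (E) *holds whenever the Gibbs measure is not unique.*

*Proof.* By Theorem 5.5, $\tau>0$. We show that the event $A$ is likely even on exponentially long tori.

**Part I: finite cylinders.** A $-$ circuit in $\mathbb Z_M\times[0,h]$ contains a $-$ crossing of the columns $2,\dots,M-2$. Given the signs there, column $0$ is entirely $+$ with probability at least $e^{-Ch}$, since we may require its two neighbouring columns to be vacant. Given that column $0$ is $+$, the rest is a planar rectangle with $+$ boundary. So (5.1) gives
$$p_M(h)\le e^{Ch-\tau M}.\tag{6.2}$$
Fix a large integer $K$ and put $L=18K\ell$. Then $p_M(9\ell)\le e^{-\tau M/2}$ for every even $M\ge L$.

**Part II: no long interfaces.** Let $T$ be the $L\times M$ torus, with $M$ a multiple of $L$. Call a $3\ell\times\ell$ or $\ell\times3\ell$ rectangle *bad* if its long sides are joined inside it by paths of both signs.

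Take a $3\ell\times\ell$ rectangle, and let $E$ be the event that it is bad with four prescribed path endpoints. Tile $T$ by repeatedly reflecting the rectangle in its sides. The measure $\mu_T$ is reflection positive in lines through sites. The chessboard estimate [4, Theorem 5.8] therefore gives
$$\mu_T(E)\le\mu_T(E^*)^{3\ell^2/(LM)},$$
where $E^*$ is the intersection of all the reflected copies of $E$.

These reflections preserve signs, and the reflected paths join up. So on $E^*$, every column of rectangles contains vertical circuits of both signs. Apply Lemma 5.1 to the $L/(9\ell)$ consecutive triples of columns. This gives $\mu_T(E^*)\le e^{-\tau ML/(18\ell)}$, and hence $\mu_T(E)\le e^{-\tau\ell/6}$.

The other orientation is treated in the same way. Thus a bad rectangle exists with probability at most $2LM(3\ell+1)^4e^{-\tau\ell/6}$. Take $M=L\lceil e^{\tau\ell/12}\rceil$. For large $\ell$ this bound is less than $1/2$.

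**Part III: conclusion.** Suppose no rectangle is bad. By (T1), each has a lengthwise crossing of some sign. If a horizontal and a vertical rectangle overlap in an $\ell\times\ell$ square, their lengthwise crossings meet. So all these crossings have the same sign.

If that sign is $+$, no $-$ path joins the long sides of any of the rectangles. This implies $A$, because a path from a site $x$ to distance $\ell$ crosses one half of $x+B_\ell$ in the short direction. An odd translation exchanges the two signs, so $\mu_T(A)\ge1/4$.

By Lemma 6.3, $\lambda_L^M\le Z_T\le4e^{\mathrm PLM}$. Hence $\varepsilon(L)\le(\log4)/M\le Ce^{-cL}$. The monotonicity in Lemma 6.2 extends this to all even $L$. ∎

## 7. Low-rank representation

This section applies to any isotropic nearest-neighbour model satisfying (E).

Label each edge of $\mathbb Z^2$ by the ordered pair of spins at its ends. A face weight then becomes a tensor in four labels, equal to zero when they disagree at a corner. For a finite set $D$ of faces, sum over the labels of its internal edges. The result is a tensor $Z_D$ in the boundary labels. For rectangles it is the vector of Section 6.2, padded with zeros.

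Define the *excess* of $D$ by $\operatorname{ex}(D):=\log\|Z_D\|-\mathrm P|D|$. The Frobenius norm is submultiplicative, so excess is subadditive over disjoint unions. By Lemma 6.2 and (E), an $a\times w$ rectangle in either orientation has
$$\operatorname{ex}\le C\,(w+ae^{-cw}).\tag{7.1}$$

Write $Z^{(L)}$ for the tensor of the $L\times L$ square, with one *leg* for each side. A *flattening* is the matrix whose rows are indexed by one leg and whose columns are indexed by the other three.

**Theorem 7.1.** *For all integers $L,u\ge1$, each flattening of $Z^{(L)}$ is within Frobenius distance $\exp(\mathrm PL^2+CL-u^2)$ of a matrix of rank at most $e^{Cu}$.*

*Proof.* If $L<4u$, the flattening itself has rank at most $|\mathcal A|^{8u}$. Otherwise consider the bottom leg. We cut $u$ layers off the bottom of the square, thin near the vertical sides and thicker towards the middle.

Let $K$ be the largest integer with $u2^{K+2}\le L$. For a column of faces $i\in\{0,\dots,L-1\}$, put $d(i)=\min(i,L-1-i)$. For $0\le j\le u$, let $k_j(i)$ be the largest $k\in\{1,\dots,K\}$ with $d(i)\ge2^k(2u-j)$, or $0$ if there is none. Put
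$$h_j(i)=j\,2^{k_j(i)}.$$
Then $0=h_0<h_1<\dots<h_u\le L/4$. Let $D_j$ be the set of faces between the staircases $h_{j-1}$ and $h_j$, and let $D_{u+1}$ be the set above $h_u$.

For $j\ge1$, the vertical steps of $h_j$ are at distances $2^k(2u-j)\in[u2^k,u2^{k+1})$ from the sides. These numbers are distinct for distinct pairs $(j,k)$, so no two staircases share an edge. Also, each of $D_1,\dots,D_u$ has exactly one edge on each vertical side of the square.

The pair $(k_{j-1}(i),k_j(i))$ always has the form $(k,k)$ or $(k-1,k)$. Columns of the first kind form rectangles of height $2^k$ and width at most $8u2^k$. Columns of the second kind form rectangles of width $2^k$ and height at most $u2^k$. There are at most four rectangles for each $k$. By (7.1),
$$\operatorname{ex}(D_j)\le C\sum_{k\le K}\big(2^k+u2^ke^{-c2^k}\big)\le C(L/u+u)\qquad(j\le u).$$
Likewise $D_{u+1}$ consists of rectangles of height at most $L$ and total width $L$. There are at most two for each $k$, of width at least $2^k$. So $\operatorname{ex}(D_{u+1})\le CL$, and
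$$\prod_{j=1}^{u+1}\|Z_{D_j}\|\le\exp\big(\mathrm PL^2+C_1(L+u^2)\big).\tag{7.2}$$

Fix the labels $e=(e_1,\dots,e_u)$ of the side edges of the $u$ layers. The corresponding block of the flattening is a product $X_1^{e_1}\cdots X_u^{e_u}Y$. Here $X_j^{e_j}$ is $Z_{D_j}$ read as a matrix between consecutive staircases, and $Y=Z_{D_{u+1}}$.

For any $r\ge1$, the singular value decomposition writes $X_j^{e_j}$ as a matrix of rank at most $r$ plus a remainder $N_j^{e_j}$ of operator norm at most $\|X_j^{e_j}\|/\sqrt r$. By telescoping, the block differs from $N_1^{e_1}\cdots N_u^{e_u}Y$ by a matrix of rank at most $ur$.

Doing this for every $e$ gives an approximation of rank at most $|\mathcal A|^{4u}ur$. Its squared error is at most
$$r^{-u}\,\|Y\|^2\sum_e\prod_{j=1}^u\|X_j^{e_j}\|^2=r^{-u}\prod_{j=1}^{u+1}\|Z_{D_j}\|^2.$$
Take $r=\lceil e^{2(C_1+1)u}\rceil$ and use (7.2). ∎

## 8. Sub-polynomial approximation for pressure

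Time is measured in bit operations. We assume that $n$ binary digits of each weight can be computed in time $\exp(O(\sqrt n))$. Rational weights are an example.

**Theorem 8.1.** *If an isotropic nearest-neighbour model on $\mathbb Z^2$ satisfies* (E)*, then a deterministic algorithm computes $\mathrm P$ within $2^{-n}$ in time $\exp(O(\sqrt n))$.*

*Proof.* By (E), choose $L=2^K=O(n)$ with $\varepsilon(L)\le2^{-n-1}$. It suffices to compute $\lambda_L^L$ with relative error $2^{-n-2}$. Let $u=\lceil C_2\sqrt n\rceil$ with $C_2$ large, and let $\chi=e^{O(u)}$ be twice the rank in Theorem 7.1.

We construct rational tensors $T_0,\dots,T_K$, each with four legs of dimension at most $\chi$. Each $T_k$ has associated isometries from its legs into those of $Z^{(2^k)}$, equal on opposite legs. These isometries are never computed. Let $\delta_ke^{\mathrm P4^k}$ be the distance from the image of $T_k$ to $Z^{(2^k)}$. Take $T_0$ to be the face tensor, rounded so that $\delta_0\le e^{-u^2}$.

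Given $T_k$, contract four copies in a $2\times2$ array, obtaining a tensor $G$. Opposite legs use the same isometry, so the image of $G$ is the contraction of the four images. By (7.1), if $\delta_k\le1$ then this image is within $\delta'e^{\mathrm P4^{k+1}}$ of $Z^{(2^{k+1})}$, where
$$\delta'=4\delta_k\,(e^{C2^k}+1)^3.$$
By Theorem 7.1, each flattening of $G$ is then within $(\delta'+e^{C2^k-u^2})e^{\mathrm P4^{k+1}}$ of a matrix of rank $\chi/2$.

For each pair of opposite legs, place the two flattenings side by side, and project both legs onto the span of the leading $\chi$ left singular vectors. The squared errors of the four projections add up to at most four times the square of the last bound. Round the result to obtain $T_{k+1}$. Allowing for rounding,
$$\delta_{k+1}\le3\delta'+3e^{C2^k-u^2}.$$
By induction $\delta_k\le e^{C_32^k-u^2}$, where $C_3$ does not depend on $C_2$. In particular $\delta_k\le1$ for all $k\le K$ when $C_2$ is large.

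A precision of $O(n^2)$ bits suffices throughout. Jacobi's method with rational plane rotations supplies exactly orthonormal bases that are optimal to this precision. So each step takes time polynomial in $\chi$ and $n$.

Finally, take the trace of $T_K$ over its top and bottom legs, and compute the operator norm of the resulting matrix. The same operation on $Z^{(L)}$ gives $\|V_L^L\|_{\mathrm{op}}=\lambda_L^L$. The partial trace increases the error by a factor of at most $|\mathcal A|^L$, and $\lambda_L^L\ge e^{\mathrm PL^2}$ by Lemma 6.2. The relative error is therefore at most $|\mathcal A|^Le^{C_3L-u^2}$, which is small enough when $C_2$ is large. ∎

**Corollary 8.2.** *The following hold at every parameter for which the Gibbs measure is not unique.*

1. *For the $\mathbb Z^2$ hard-core model, $\mathrm P=\frac12\log\gamma-\frac12\log\hat\pi$, and $\pi_n$ converges to $\hat\pi$ exponentially fast.*
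2. *For the $\mathbb Z^2$ hard-core model and the Ising antiferromagnet in a field, with weights computable as above, $\mathrm P$ can be approximated within $1/N$ in deterministic time $\exp(O(\sqrt{\log N}))$.*

*Proof.* We have $\tau>0$ by Theorem 5.5. The proof of Proposition 6.1 shows that the half-plane probabilities converge exponentially, uniformly over rectangles containing $B_n$. This is the hypothesis from which the formula in part 1 is derived in [1, Section 9]. Part 2 follows from Theorems 6.4 and 8.1. ∎

**Remark.** The constants in Corollary 8.2 depend on the parameters, whereas those in Theorem 5.5 and Corollary 5.6 are absolute. By [5, 24], the hard-core non-uniqueness region has at least one boundary point, and all its boundary points lie in $[2.538,\,5.3506]$. Corollary 5.6 shows that each is a continuous transition with infinite correlation length. Whether there is exactly one remains open.
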